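\documentclass[11pt,twoside]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thma}{Theorem}[section]
\newtheorem{lemma}[thma]{Lemma}
\newtheorem{prop}[thma]{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Airy and Pearcey paths at the liquid-gas boundary]{Airy and Pearcey paths at the liquid-gas boundary of periodic Aztec diamonds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the scaling limit of the Aztec diamond with arbitrary doubly periodic weights at every point of every liquid-gas boundary. We couple the tiling with a sample of the full-plane gas so that the two differ only along disjoint lattice paths. Near the boundary point these paths backtrack by $O(\log n)$, and their scaling limit is independent of the gas. At a regular point they converge locally uniformly to the Airy line ensemble. At a cusp they converge to a continuous version of the Pearcey process. Earlier limit theorems for heights or paths at such a boundary concern the two-periodic weights and a point on the diagonal.
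\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Periodic Aztec diamonds and the liquid-gas boundary}

Let $\GG$ be the bipartite graph with black and white vertices
\[
\mathtt B=\{(x,y)\in\Z^2: x\text{ odd},\ y\text{ even}\},\qquad
\mathtt W=\{(x,y)\in\Z^2: x\text{ even},\ y\text{ odd}\},
\]
in which two vertices are adjacent if they differ by $(\pm1,\pm1)$. We identify a face with its centre and write $p=(x_p,y_p)$ for points of the plane. The \emph{Aztec diamond} $\GG_n$ is the subgraph induced by the vertices in $[0,2n]^2$. Fix positive edge weights that are invariant under $2\ell\Z^2$ for some $\ell\ge1$; every doubly periodic weighting has this form. The measure $\PP_n$ gives each dimer covering of $\GG_n$, or equivalently each domino tiling, a probability proportional to the product of its edge weights.

Let $M$ be a covering of $\GG_n$ and $M'$ a covering of $\GG$. Ignore the edges with no endpoint in $\GG_n$. Orient the edges of $M\setminus M'$ from black to white and those of $M'\setminus M$ from white to black. Then $M\triangle M'$ consists of disjoint oriented \emph{loops} and \emph{paths}, and the paths begin and end just outside $\GG_n$. The difference of the \emph{height functions}, $h_M-h_{M'}$, is the function on faces that increases by one when a loop or path is crossed from its left side to its right side. It is defined up to a constant. Up to sign, one unit of this height is four units in the normalization of \cite{BCJ18}.

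For large $n$ the tiling splits into solid, liquid and gas regions, also called frozen, rough and smooth \cite{KOS}. Their geometry for general periodic weights is described in \cite{BB,BdT}. At a liquid-solid boundary the outermost deviation from the frozen pattern is a lattice path, which for uniform weights converges to the Airy process \cite{Joh}. A gas has defects everywhere, so this rule does not locate a liquid-gas boundary.

Work on this boundary has concentrated on the two-periodic weights, which have one parameter $a\in(0,1)$ and one gas region. Chhita and Johansson \cite{CJ} found the extended Airy kernel as a lower order term of the inverse Kasteleyn matrix where the boundary meets the diagonal. Duits and Kuijlaars \cite{DK} found the double integral part of the Pearcey kernel in the same role at a cusp. Beffara, Chhita and Johansson \cite{BCJ18} proved that height increments at the diagonal point, averaged over many parallel lines, converge to the extended Airy point process. Lattice paths were linked to this limit for $a<1/3$ in \cite{BCJ22}, and for $a$ tending to zero with $n$ in \cite{JM}.

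The strongest result we know of is due to Chhita, Dauvergne and Finn \cite{CDF}. For the two-periodic weights and the diagonal point, they show that the height function converges to an Airy surface plus independent gas noise. They also show that certain Temperleyan paths converge to the Airy line ensemble, in the sense of finite-dimensional distributions. Their argument uses a correspondence between this model and biased spanning forests.

We remove the restrictions on the weights and on the boundary point, cusps included, and prove locally uniform convergence of a family of lattice paths.

\subsection{Definition of the scaling and of the limit}\label{sec:scaling}

We use the spectral description of the weights from \cite{Fock,BCdT}, recalled in Section~\ref{sec:particles}. It consists in part of a compact Riemann surface $\Sigma$ of genus $g$, with an antiholomorphic involution $\sigma$ whose fixed points form $g+1$ circles $A_0,\dots,A_g$. The circle $A_0$ carries marked points $\alpha_i,\gamma_i,\beta_i,\delta_i$, called \emph{angles}, which are $\ell$-periodic in $i\in\Z$. The four families lie in disjoint open arcs $I_\alpha,I_\gamma,I_\beta,I_\delta$, in this cyclic order. Angles in one family may coincide. The circles $A_1,\dots,A_g$ index the gas phases. With $E$ denoting the prime form, put
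\[
Z_0(u)=\prod_{i=1}^\ell\frac{E(\beta_i,u)}{E(\delta_i,u)},\qquad
Z_1(u)=\prod_{i=1}^\ell\frac{E(\delta_i,u)}{E(\gamma_i,u)},\qquad
Z_2(u)=\prod_{i=1}^\ell\frac{E(\alpha_i,u)}{E(\beta_i,u)}.
\]

Fix $A\in\{A_1,\dots,A_g\}$, let $\nu$ be the corresponding full-plane gas measure, and fix $u_0\in A$. There is a unique real pair $(x_*,y_*)$ such that the differential of
\[
F=\ell^{-1}(\log Z_0+x_*\log Z_1+y_*\log Z_2)
\]
has a multiple zero at $u_0$. This pair lies in $(0,1)^2$, and the multiplicity is $k-1$ with $k\in\{3,4\}$; see Lemma~\ref{lem:zeros}. As $u_0$ runs through $A$, the point $(x_*,y_*)$ traces the boundary of the gas region in the diamond rescaled to $[0,1]^2$ \cite{BB,BdT}. The regular points have $k=3$ and the cusps have $k=4$.

After a symmetry of the square, as explained in Section~\ref{sec:particles}, we may assume the following. The relation $Z_2/Z_2(u_0)=e^{-2\ell\zeta}$ defines a local coordinate $\zeta$ vanishing at $u_0$. Writing $Z_1/Z_1(u_0)=e^{2\ell\Lambda(\zeta)}$ and subtracting a constant from $F$, we have expansions with real coefficients
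\begin{equation}\label{eq:normal}
\Lambda(\zeta)=v\zeta+\kappa\zeta^2+O(\zeta^3),\qquad
F(\zeta)=\varsigma\kappa_1\zeta^k/k+O(\zeta^{k+1}),
\end{equation}
where $\kappa,\kappa_1>0$, $\varsigma=\pm1$, and $\varsigma=1$ if $k=3$. The vector $(1,v)$ is tangent to the boundary. Put $\eps=(\kappa_1n)^{-1/k}$ and give a point $p$ the \emph{scaled coordinates}
\begin{equation}
\tau_p=\kappa\eps^2(x_p-2nx_*),\qquad
\xi_p=\eps\big(y_p-2ny_*-v(x_p-2nx_*)\big).
\end{equation}

For $1\le j\le k-1$, let $\mathcal C_j$ consist of the two rays from the real point $k-2j$ in the directions $e^{\pm\ii\pi j/k}$, oriented upwards. Define
\begin{equation}\label{eq:Ktilde}
\tilde{\mathcal K}(\tau,\xi;\tau',\xi')=\sum_{i,j}\frac{j-i}{(2\pi\ii)^2}
\int_{\mathcal C_i}dz\int_{\mathcal C_j}dz'\,
\frac{e^{\varsigma z^k/k+\tau z^2-\xi z}}{e^{\varsigma z'^k/k+\tau'z'^2-\xi'z'}}\,\frac1{z-z'},
\end{equation}
where the sum is over $1\le i,j\le k-1$ with $(-1)^i=-\varsigma$ and $(-1)^j=\varsigma$. Let $\mathfrak p_\tau(\xi)=(4\pi\tau)^{-1/2}e^{-\xi^2/(4\tau)}$ and
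\begin{equation}
\mathcal K(\tau,\xi;\tau',\xi')=\tilde{\mathcal K}(\tau,\xi;\tau',\xi')-\one_{\tau>\tau'}\,\mathfrak p_{\tau-\tau'}(\xi-\xi').
\end{equation}
For $k=3$ this is, up to conjugation and transposition, the extended Airy kernel in the variables $(\tau,\xi+\tau^2)$. It is therefore a correlation kernel of the parabolic Airy line ensemble $\mathcal L_1>\mathcal L_2>\cdots$, a locally finite family of continuous curves \cite{CH}. For $k=4$ it is the extended Pearcey kernel \cite{TW} after a linear change of time. The two values of $\varsigma$ give the two directions of time.

\subsection{Main Theorem}

\begin{thma}\label{thm:main}
Fix any doubly periodic weights, any gas phase $\nu$, and any point of the boundary of its gas region, as above. One can construct on one probability space coverings $M_n$ with law $\PP_n$, a covering $M'$ with law $\nu$, and a vaguely continuous process $(\mathcal X_\tau)_{\tau\in\R}$ of point measures on $\R$ with the following properties. The process $\mathcal X$ is determinantal with kernel $\mathcal K$ and is independent of $M'$, and $M_n\triangle M'$ consists of paths only. Moreover, statements {\rm(1)--(3)} hold almost surely, and {\rm(4)} holds if $k=3$.
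\begin{enumerate}
\item Let $\mathcal S_n$ be the set of vertices of the paths, in scaled coordinates, and let $\mathcal S=\{(\tau,\xi):\mathcal X_\tau(\{\xi\})>0\}$. Every point of $\mathcal S$ is a limit of points of $\mathcal S_n$. Every compact set disjoint from $\mathcal S$ is disjoint from $\mathcal S_n$ for large $n$.

\item There is a locally constant function $\mathcal H:\R^2\setminus\mathcal S\to\Z$ with $\mathcal H(\tau,\xi)-\mathcal H(\tau,\xi')=\mathcal X_\tau((\xi,\xi'))$ for $\xi<\xi'$. For a suitable choice of the additive constants, on each compact subset of $\R^2\setminus\mathcal S$ and for all large $n$,
\begin{equation}\label{eq:height}
h_{M_n}(f)=h_{M'}(f)+\mathcal H(\tau_f,\xi_f).
\end{equation}

\item There is a deterministic constant $C$ such that, for each $T$ and all large $n$, if a path runs from $p$ to $q$ within $\{|\tau|,|\xi|\le T\}$, then
\begin{equation}\label{eq:cone}
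|y_q-y_p-v(x_q-x_p)|\le x_q-x_p+C\log n.
\end{equation}

\item We have $\mathcal X_\tau=\sum_i\delta_{\mathcal L_i(\tau)}$ for a parabolic Airy line ensemble $\mathcal L$. Let $c_*>0$ be a small constant and let $x_0$ be an odd integer nearest to $2nx_*$. Descend the line $x=x_0+\frac12$ from height $\lfloor(2y_*+c_*)n\rfloor$, and number the distinct paths in the order in which they are first met. Fix $i$ and $T$, and let $\Gamma_{n,i}$ be the maximal arc of the $i$th path in the strip $|\tau|\le T$ that contains this meeting point. With probability tending to one, $\Gamma_{n,i}$ crosses the strip, and
\[
\max_{p\in\Gamma_{n,i}}|\xi_p-\mathcal L_i(\tau_p)|\longrightarrow0\qquad\text{in probability}.
\]
If $h_{M_n}-h_{M'}$ is normalized to vanish where the descent starts, then \eqref{eq:height} holds with probability tending to one with $\mathcal H(\tau,\xi)=\#\{i:\mathcal L_i(\tau)>\xi\}$.
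\end{enumerate}
\end{thma}

The descent in (4) starts at a macroscopic distance inside the gas. So there is a last path, and it converges to the Airy$_2$ process minus a parabola. Formula \eqref{eq:height} identifies the height increments without the averaging used in \cite{BCJ18}.

The paths are defined with the help of $M'$, but their limit can be read from $M_n$ alone; see \eqref{eq:intrinsic}. They are not the Temperleyan paths of \cite{CDF}, about which we make no claim. We do not study the additive constant in (2), for which see \cite{BN}. At a cusp the convergence is local, and we do not label the limiting curves globally. It is still uniform in time, whereas the Pearcey limit for lozenge tilings in \cite{HYZ} concerns finitely many times.

\subsection{Heuristic Interpretation}

Superimpose the tiling on an independent gas sample. The loops carry the local noise, and reversing them does not change the law of the tiling. The paths carry the Airy or Pearcey statistics. The difficulty is that a path could have long thin fingers, which averages of the height function cannot detect.

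We exclude them with the Cauchy--Schwarz inequality. It bounds the probability that a path runs from $p$ to $q$ by the geometric mean of two monomer correlations, one in the diamond and one in the gas. In a suitable gauge the first does not grow exponentially, while the second decays exponentially unless $q-p$ points along $(1,v)$. The paths are therefore nearly graphs of functions, and smooth linear statistics are enough to identify their limit.

Several tools come from earlier work. Reversal of loops is used in \cite{She,KOS}. Double-dimer curves are related to monomer correlations in \cite{QT}, and monomers are represented by sign changes along a dual path in \cite{Dub}. Our formula for the inverse Kasteleyn matrix is that of Boutillier and de Tili\`ere \cite{BdT} with different contours, and the count of critical points follows \cite{BB}. The splitting of traces into a gas part and a remainder follows \cite{BCJ18}, and commutator estimates for linear statistics appear in \cite{BD}.

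\subsection{Organization}

Section~\ref{sec:particles} recalls the Kasteleyn matrix and introduces a particle process. Section~\ref{sec:asymp} states the asymptotic formulas. Section~\ref{sec:proof} proves Theorem~\ref{thm:main} from these and from two lemmas, which are proved in Section~\ref{sec:lemmas}. Section~\ref{sec:steep} proves the asymptotic formulas. Constants $C,c>0$ may change from line to line and do not depend on $n$.

\section{Inverse Kasteleyn matrix and the particle process}\label{sec:particles}

We use the conventions of \cite{BdT}. Let $\theta$ be the Riemann theta function of $\Sigma$, which is positive on $\R^g$. Divisors in its argument are read through the Abel map. The prime form satisfies $E(u,u')\sim u'-u$ in a local coordinate. Define divisors $\mathbf d(x,y)=\mathbf d_1(x)+\mathbf d_2(y)$ by
\[
\mathbf d_1(x)=\gamma_1-\delta_1+\gamma_2-\cdots\quad(x\text{ terms}),\qquad
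\mathbf d_2(y)=-\alpha_1+\beta_1-\alpha_2+\cdots\quad(y\text{ terms}),
\]
continued to negative arguments by the same recursion. For a divisor $\mathbf e=\sum n_jp_j$ put $E_{\mathbf e}(u)=\prod E(p_j,u)^{n_j}$. For $t\in\R^g$, $b\in\mathtt B$ and $w\in\mathtt W$, set, on the universal cover of $\Sigma$,
\[
\phi_b(u)=\theta(t+\mathbf d(b)-u)E_{-\mathbf d(b)}(u),\qquad
\psi_w(u)=\theta(t+\mathbf d(w)+u)E_{\mathbf d(w)}(u).
\]
The product $\phi_b\psi_w$ has no pole in $I_\delta$ if $x_b>x_w$, and none in $I_\gamma$ if $x_b<x_w$. It has no pole in $I_\alpha$ if $y_b>y_w$, and none in $I_\beta$ if $y_b<y_w$. We call the two arcs selected in this way \emph{free} for $(b,w)$.

The circles $A_j$ cut $\Sigma$ into two halves. Let $\Sigma^+$ be the open half in which $\operatorname{Im}\zeta>0$ near $u_0$. A \emph{symmetric contour} is a cycle $\mathsf C^+-\sigma\mathsf C^+$, where $\mathsf C^+$ is a piecewise smooth curve through $\Sigma^+$ from a point of $A$ to a point of $A_0$ that is not an angle. The following statement collects what we quote about the weights.

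\begin{thma}[\cite{Fock,BCdT}]\label{thm:fock}
For any positive $2\ell\Z^2$-periodic weights, one can choose $\Sigma$, the angles and $t$ so that the following hold.
\begin{enumerate}
\item For an edge $wb$ with $\mathbf d(b)-\mathbf d(w)=\lambda+\lambda'$ and adjacent faces $f,f'$, put
\[
K(w,b)=\frac{E(\lambda,\lambda')}{\theta(t+\mathbf d(f))\,\theta(t+\mathbf d(f'))},
\]
where the order of $\lambda,\lambda'$ is fixed by the orientation of the plane. Then $K$ is a $2\ell\Z^2$-periodic Kasteleyn matrix, and $|K|$ is gauge equivalent to the given weights.
\item We have $K\phi=0$ and $\psi K=0$. Each $\phi_b\psi_w$ is a meromorphic $1$-form on $\Sigma$, and $Z_1,Z_2$ are meromorphic functions. Translation by $(2\ell,0)$ multiplies $\phi$ by $Z_1$ and divides $\psi$ by $Z_1$. The same holds for $(0,2\ell)$ and $Z_2$.
\item After a global change of sign of $\psi$ if necessary, the kernel
\begin{equation}\label{eq:G}
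G(b,w)=\frac1{2\pi\ii}\int_{\mathsf C}\phi_b\psi_w,
\end{equation}
where $\mathsf C$ is any symmetric contour through an arc that is free for $(b,w)$, satisfies $KG=I$ and $GK=I$. It is the inverse Kasteleyn matrix of the gas Gibbs measure $\nu$.
\end{enumerate}
\end{thma}

We can now justify the normalization \eqref{eq:normal}. The form of the weights $|K|$ is preserved by the symmetries of the diamond, with a new $t$ and a relabelling of the angles that depend only on $n$ modulo $\ell$. We treat these residue classes separately. By Lemma~\ref{lem:zeros}, $dZ_1$ and $dZ_2$ do not both vanish at $u_0$. The diagonal reflection replaces $(Z_1,Z_2)$ by $(1/Z_2,1/Z_1)$, so we can arrange $dZ_2(u_0)\ne0$. The same lemma gives $\kappa\neq0$. The reflection $x\mapsto2n-x$ inverts $Z_1$ and so changes the sign of $\kappa$. The reflection $y\mapsto2n-y$ replaces $\zeta$ by $-\zeta$ and preserves $dF$. It keeps $\kappa$ and, for $k=3$, changes $\varsigma$.

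Let $\rho(p)=Z_1(u_0)^{x_p/(2\ell)}Z_2(u_0)^{y_p/(2\ell)}$, with fixed branches. Multiply $K(w,b)$ by $\rho(b)/\rho(w)$, divide $\phi_b$ by $\rho(b)$, and multiply $\psi_w$ by $\rho(w)$. We use this gauge from now on, write $\wt=|K|$, and normalize $Z_1(u_0)=Z_2(u_0)=1$. Near $u_0$,
\begin{equation}\label{eq:hat}
\phi_b=\hat\phi_b(\zeta)e^{x_b\Lambda(\zeta)-y_b\zeta}\sqrt{d\zeta},\qquad
\psi_w=\hat\psi_w(\zeta)e^{-x_w\Lambda(\zeta)+y_w\zeta}\sqrt{d\zeta},
\end{equation}
where $\hat\phi,\hat\psi$ are holomorphic in $\zeta$ and periodic in the vertex. Let $K_n$ be the restriction of $K$ to $\GG_n$, and put $D=K_n^{-1}-G$.

For odd $x$, \emph{column $x$} is the set of black vertices with $x_b=x$. We write $\one_x$ for its indicator and $\tau_x$ for its scaled time. Split $K=K^++K^-$, where $K^+$ contains the entries with $x_w>x_b$. A covering $M$ has a \emph{particle} at $b$ if $b$ is matched to its right, and $\eta_M(b)$ is the indicator of this event. A \emph{test function} is a compactly supported Lipschitz function $\varphi:\R\to\R$. Put
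\begin{equation}
X^M_x(\varphi)=\sum_{b:\,x_b=x}\varphi(\xi_b)\big(\eta_M(b)-\EE_\nu\eta(b)\big).
\end{equation}
Let $J$ be the restriction of $K$ to some set of edges, and let $\chi$ be a function on the black vertices of $\GG_n$ that vanishes near the boundary. Kenyon's determinantal formula \cite{Ken} gives
\begin{equation}\label{eq:det}
\EE_n\prod_b\big(1+\chi(b)\one\{b\text{ is matched along an edge of }J\}\big)=\det(I+\chi K_n^{-1}J).
\end{equation}
The same holds for $\nu$, with $G$ in place of $K_n^{-1}$.

\section{Asymptotic formulas}\label{sec:asymp}

Let $\Log=\frac1{2\ell}(\log|Z_1|,\log|Z_2|)$, and let $\mathcal O\subset\R^2$ be the interior of the convex hull of $\Log(A)$. Define the windows
\[
\mathcal W_T=\begin{cases}
\{p:|\tau_p|\le T,\ -T\le\xi_p\le c_*n\eps+T\}&\text{if }k=3,\\
\{p:|\tau_p|\le T,\ |\xi_p|\le T\}&\text{if }k=4.
\end{cases}
\]
Put $a=\hat\phi(0)$ and $a^*=\hat\psi(0)K^-=-\hat\psi(0)K^+$. Both are periodic functions on $\mathtt B$.

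\begin{prop}\label{prop:asymp}
There are $\lambda_0,c_*>0$ such that the following hold. In {\rm(3)--(5)}, $T$ is arbitrary and the constants may depend on it.
\begin{enumerate}
\item The origin lies on $\partial\mathcal O$. If $e\ne0$ is not a positive multiple of $(1,v)$, then $B\cdot e<0$ for some $B\in\mathcal O$. For each $B\in\mathcal O$ there are $C_B,c_B>0$ with
\[
|G(b,w)|\le C_Be^{B\cdot(b-w)-c_B|b-w|}.
\]
\item Write $m=x_b-x_w$ and $s=y_b-y_w-vm$. For $0\le\lambda\le\lambda_0$,
\begin{equation}\label{eq:gauss}
|G(b,w)|\le C|m|^{-1/2}e^{-\lambda|s|+C\lambda^2|m|}.
\end{equation}
If $m<0$, then $|G(b,w)|\le Ce^{-c|b-w|}$. If $m>0$, then, uniformly in $s$,
\begin{equation}\label{eq:clt}
G(b,w)=a_b\hat\psi_w(0)\,\mathfrak p_{\kappa m}(s)+O(1/m).
\end{equation}
\item Uniformly for $b,w$ with scaled coordinates in $[-T,T]^2$,
\[
D(b,w)=-\eps\,a_b\hat\psi_w(0)\,\tilde{\mathcal K}(\tau_b,\xi_b;\tau_w,\xi_w)+o(\eps).
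\]
\item If $k=3$ and $b,w\in\mathcal W_T$, then $|D(b,w)|\le C\eps e^{-\xi_b-\xi_w}+Ce^{-cn}$.
\item For $b,w\in\mathcal W_T$ we have $D=D_0+O(e^{-cn})$. Here $D_0$ is defined on all of $\mathtt B\times\mathtt W$, satisfies $KD_0=0$ and $D_0K=0$, and for $|\tau_b|,|\tau_w|\le T$ obeys
\[
|D_0(b,w)|\le C\eps\,\varpi(\xi_b)\varpi(\xi_w),\qquad
\varpi(\xi)=\int_0^{\lambda_0/(2\eps)}e^{\lambda|\xi|-c\lambda^3}\,d\lambda.
\]
\end{enumerate}
\end{prop}

In particular $D=O(\eps)$ on $\mathcal W_T$. The proof is in Section~\ref{sec:steep}. We record a consequence for the kernel $\Pi_x=\one_xGK^+\one_x$ of the gas particles in one column.

\begin{lemma}\label{lem:proj}
We have $\Pi_x^2=\Pi_x$ and $\Pi_xa=0$. The sum of $a_ba_b^*$ over one period of any column equals $2\ell$.
\end{lemma}

\begin{proof}
Let $f$ be bounded, with $Kf=0$ to the right of column $x$. Then $K\one_{\ge x}f=K^-\one_xf$. By Proposition~\ref{prop:asymp}(2) we may apply $G$ and exchange the sums, which gives
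\begin{equation}\label{eq:green}
GK^-\one_xf=\one_{\ge x}f.
\end{equation}
Since $\Pi_x=\one_x-\one_xGK^-\one_x$, it follows that $\Pi_xf=0$. Taking for $f$ the function $a$, and then the columns of the matrix $GK^-\one_x$, proves the first two claims.

Now let $f$ be the first Taylor coefficient of $\hat\phi$ at $\zeta=0$ that is not identically zero. It is periodic and $Kf=0$. Evaluate \eqref{eq:green} at $b$, and let $x_b\to\infty$ with $b$ fixed modulo the periods. By \eqref{eq:gauss}, \eqref{eq:clt} and dominated convergence,
\[
f_b=\frac{a_b}{2\ell}\sum_{b'}a^*_{b'}f_{b'},
\]
where the sum is over one period of column $x$. Thus $a\not\equiv0$, so $f=a$, and the last claim follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We rely on the next two lemmas, which are proved in Section~\ref{sec:lemmas}. The \emph{monomer correlation} $\mathsf Z_n(b,w)$ is the partition function of $\GG_n\setminus\{b,w\}$ divided by that of $\GG_n$, for the weights $\wt$. Throughout this section, $M\sim\PP_n$ and $M'\sim\nu$ are independent.

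\begin{lemma}\label{lem:monomer}
For each $B\in\mathcal O$ there is a constant $C_B$ such that, for every $T$ and all $n\ge n_0(B,T)$,
\[
\mathsf Z_n(b,w)\le C_Be^{B\cdot(b-w)}\qquad\text{if }b\in\mathcal W_T\text{ and }|B|\,|b-w|\le\tfrac18\log n.
\]
\end{lemma}

\begin{lemma}\label{lem:stat}
Let $\varphi,\varphi_1,\dots,\varphi_q$ be test functions, and let $|\tau_x|,|\tau_{x'}|\le T$.
\begin{enumerate}
\item For every $j\geq1$, $\EE|X^{M'}_x(\varphi)|^{2j}\le C_j\eps^j$.
\item $\EE|X^M_x(\varphi)-X^M_{x'}(\varphi)|^8\le C(\tau_x-\tau_{x'})^2$.
\item If $\tau_{x_i}\to\tau_i$ with distinct limits, then $\sum_iX^M_{x_i}(\varphi_i)$ converges in law to $\sum_i\mathcal X_{\tau_i}(\varphi_i)$, where $(\mathcal X_{\tau_i})$ is determinantal with kernel $\mathcal K$.
\end{enumerate}
\end{lemma}

The coupling comes from the following standard observation.

\begin{lemma}\label{lem:flip}
Given the multiset union of $M$ and $M'$, the orientations of the loops are independent and uniform. The covering obtained from $M$ by replacing its edges on every loop by those of $M'$ has law $\PP_n$.
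\end{lemma}

\begin{proof}
Condition on the edges of $M'$ that are not contained in $\GG_n$. By the Gibbs property of $\nu$, the probability of the pair is then proportional to the product of the weights of its edges in $\GG_n$. Exchanging $M$ and $M'$ on any set of loops preserves this product and the conditioning. The orientations of the paths are determined by their end edges, which belong to $M'$.
\end{proof}

The main step is to show that the paths are directed.

\begin{lemma}\label{lem:directed}
There are a constant $C$, a length $L$ proportional to $\log n$, and a sequence $T_n\to\infty$ such that, for large $n$, the following event $\mathcal E_n$ has probability at least $1-n^{-7}$. Every loop of $M\triangle M'$ that meets $\mathcal W_{T_n}$ has diameter at most $4L$, and every arc of a path that runs from $p$ to $q$ within $\mathcal W_{T_n}$ satisfies \eqref{eq:cone}.
\end{lemma}

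\begin{proof}
For a simple lattice path $\omega$ from a black vertex $b$ to a white vertex $w$, let $\omega_1$ and $\omega_2$ be the sets of its odd-numbered and even-numbered edges. A covering of $\GG_n$ and a covering of $\GG_n\setminus\{b,w\}$ together determine one such path and two arbitrary coverings of its complement. Hence
\begin{equation}\label{eq:pathsum}
\sum_{\omega:b\to w}\PP_n(\omega_1\subset M)^2\,\frac{\wt(\omega_2)}{\wt(\omega_1)}=\mathsf Z_n(b,w).
\end{equation}
Translate fixed $b,w$ by a period vector within bounded distance of $2n(x_*,y_*)$. Since $D=O(\eps)$, the probabilities in \eqref{eq:pathsum} converge to those under $\nu$. Fatou's lemma and Lemma~\ref{lem:monomer} give, for all $b,w$ and all $B\in\mathcal O$,
\begin{equation}\label{eq:gassum}
\sum_{\omega:b\to w}\nu(\omega_1\subset M')^2\,\frac{\wt(\omega_2)}{\wt(\omega_1)}\le C_Be^{B\cdot(b-w)}.
\end{equation}

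Write $b\rightsquigarrow w$ if a loop or path of $M\triangle M'$ contains an oriented arc from $b$ to $w$. By independence, the Cauchy--Schwarz inequality and \eqref{eq:pathsum},
\[
\PP(b\rightsquigarrow w)\le\sum_\omega\PP_n(\omega_1\subset M)\,\nu(\omega_2\subset M')
\le\mathsf Z_n(b,w)^{1/2}\Big(\sum_\omega\nu(\omega_2\subset M')^2\frac{\wt(\omega_1)}{\wt(\omega_2)}\Big)^{1/2}.
\]
Suppose $b,w$ are not adjacent. Deleting the end edges of $\omega$ and reversing it gives a path from a black neighbour of $w$ to a white neighbour of $b$, whose odd-numbered edges are $\omega_2$. So \eqref{eq:gassum} bounds the last sum by $Ce^{B\cdot(w-b)}$. Whenever Lemma~\ref{lem:monomer} applies to $(b,w)$ with $B'\in\mathcal O$, we obtain
\begin{equation}\label{eq:key}
\PP(b\rightsquigarrow w)\le C_{B,B'}\exp\big(\tfrac12(B-B')\cdot(w-b)\big).
\end{equation}

Let $\mathcal N_r=\{(x,y):|y-vx|\le rx\}$. By Proposition~\ref{prop:asymp}(1) and compactness, there are $c_1>0$ and finitely many $B\in\mathcal O$ such that each $e\notin\mathcal N_{1/2}$ satisfies $B\cdot e\le-3c_1|e|$ for one of them. Put $L=(10/c_1)\log n$, and choose $B'\in\mathcal O$ with $|B'|\le c_1/300$. Fix $T$. Then \eqref{eq:key} gives $\PP(b\rightsquigarrow w)\le Cn^{-10}$ whenever
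\[
b\in\mathcal W_{T+1},\qquad L\le|w-b|\le3L,\qquad w-b\notin\mathcal N_{1/2}.
\]
There are $O(n^2L^2)$ such pairs, so with probability at least $1-n^{-7}$ none of these events occurs. Assume this. Any long arc can be made to run from black to white by deleting at most one edge at each end. Therefore, if an arc has an endpoint in $\mathcal W_T$ and its displacement has length in $[2L,2L+2]$, then its displacement lies in $\mathcal N_1$.

A loop through $p\in\mathcal W_T$ cannot contain a vertex $q$ with $|q-p|\in[2L,2L+2]$, since both $q-p$ and $p-q$ would lie in $\mathcal N_1$. Its diameter is thus at most $4L$. Next, cut an arc from $p$ to $q$ in $\mathcal W_T$ each time it reaches distance $2L$ from the previous cut. This writes $q-p$ as a sum of vectors in the convex cone $\mathcal N_1$ and one vector of length less than $2L$, which proves \eqref{eq:cone}. Neither $C$ nor $L$ depends on $T$, so we may let $T$ grow slowly with $n$.
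\end{proof}

\subsection*{Comparison of the paths with the particles}

The event $\mathcal E_n$ does not depend on the orientations of the loops. We work on this event. A \emph{strand} is a maximal arc of a path in $\mathcal W_{T_n}$. Suppose a strand meets column $x$ in $\mathcal W_T$, where $T$ is fixed and $n$ is large. By \eqref{eq:cone}, its vertices in that column are within $CL$ of each other, and it starts to the left of the column and ends to the right. Its signed number of crossings of the vertical line at $x+\frac12$ is therefore one. Let $\mu_{n,x}$ be the measure on $\R$ with one unit atom for each strand that meets column $x$, placed at the $\xi$-coordinate of its highest vertex in the column.

The difference $\eta_M(b)-\eta_{M'}(b)$ is the signed number of crossings of this line by edges at $b$. Separating loops from paths, we write
\begin{equation}\label{eq:split}
X^M_x(\varphi)-X^{M'}_x(\varphi)=Y^{\rm loop}_x(\varphi)+Y^{\rm path}_x(\varphi).
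\end{equation}
At most $C/\eps$ loops contribute. Each has $O(L)$ crossings, with total sign zero, and so contributes $O(\eps L^2)$. Lemma~\ref{lem:flip} and Hoeffding's inequality give
\begin{equation}\label{eq:hoeffding}
\PP\big(\mathcal E_n,\ |Y^{\rm loop}_x(\varphi)|>\eps^{1/3}\big)\le2\exp(-c\eps^{-1/3}L^{-4}).
\end{equation}

Let $U$ be the $1$-neighbourhood of the support of $\varphi'$. The same count of crossings gives
\[
|Y^{\rm path}_x(\varphi)-\mu_{n,x}(\varphi)|\le C\eps L^2\mu_{n,x}(U)\le CL^2.
\]
Apply the second bound to a test function $\varphi_1\ge\one_U$, and insert the result in the first bound. This gives
\begin{equation}\label{eq:compare}
|Y^{\rm path}_x(\varphi)-\mu_{n,x}(\varphi)|\le C\eps L^2\big(Y^{\rm path}_x(\varphi_1)+CL^2\big).
\end{equation}
For $k=3$, \eqref{eq:compare} also holds when $\varphi$ and $\varphi_1$ are trapezoids with ramps of unit length and height whose plateaus grow with $n$, provided their supports stay in the $\xi$-range of $\mathcal W_T$.

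\subsection*{The coupling and statements (1)--(3)}

Let $\mathcal F$ be the countable set of piecewise linear test functions with rational nodes and values. Interpolate $X^M_x(\varphi)$ linearly in $\tau_x$. By Lemma~\ref{lem:stat}(2),(3) and Kolmogorov's criterion, these processes converge jointly in law in $C(\R)^{\mathcal F}$. By Skorokhod's theorem we can choose coverings $\hat M_n\sim\PP_n$ for which the convergence is almost sure. Take $M'$ independent of the whole sequence. Let $M_n$ be obtained from $\hat M_n$ and $M'$ as in Lemma~\ref{lem:flip}. Then $M_n\sim\PP_n$, and $M_n\triangle M'$ consists of the paths of $\hat M_n\triangle M'$.

Apply the preceding estimates with $M=\hat M_n$. By the Borel--Cantelli lemma, almost surely $\mathcal E_n$ holds for all large $n$. This proves (3). In the same way, Lemma~\ref{lem:stat}(1) with $j$ large and \eqref{eq:hoeffding} show that $X^{M'}_x(\varphi)$ and $Y^{\rm loop}_x(\varphi)$ tend to zero locally uniformly in $\tau_x$, for all $\varphi\in\mathcal F$.

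By \eqref{eq:split} and \eqref{eq:compare}, $\mu_{n,x}(\varphi)$ has the same continuous, locally uniform limit as $X^{\hat M_n}_x(\varphi)$. The $\mu_{n,x}$ are point measures. Hence there is a vaguely continuous process of point measures $\mathcal X$ such that, almost surely,
\begin{equation}\label{eq:vague}
\mu_{n,x(n)}\to\mathcal X_\tau\quad\text{vaguely, whenever }\tau_{x(n)}\to\tau.
\end{equation}
It is determinantal with kernel $\mathcal K$ by Lemma~\ref{lem:stat}(3). It is a function of the sequence $(\hat M_n)$, so it is independent of $M'$. We also get
\begin{equation}\label{eq:intrinsic}
X^{M_n}_{x(n)}(\varphi)=X^{M'}_{x(n)}(\varphi)+Y^{\rm path}_{x(n)}(\varphi)\longrightarrow\mathcal X_\tau(\varphi),\qquad\varphi\in\mathcal F.
\end{equation}

Every atom of $\mu_{n,x}$ comes from a vertex of a path. Conversely, every vertex of a path in $\mathcal W_T$ is within lattice distance $CL$ of a vertex that gives an atom. So \eqref{eq:vague} implies (1).

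Put $H_n=h_{M_n}-h_{M'}$. By (1), $H_n$ is eventually constant near any horizontal segment, in scaled coordinates, that avoids $\mathcal S$. Consider a vertical segment with endpoints $(\tau,\xi),(\tau,\xi')\notin\mathcal S$, where $\xi<\xi'$. The increment of $H_n$ from its top to its bottom counts the strands in between, so it eventually equals $\mathcal X_\tau((\xi,\xi'))$. The set $\mathcal S$ is closed and has discrete vertical sections. By compactness of time intervals, any two points of its complement are joined by finitely many segments of these two kinds. Normalize $H_n$ to vanish at one point of the complement. Then $H_n$ is eventually equal to a fixed integer near each point of the complement. This defines $\mathcal H$ and proves (2).

\subsection*{Statement (4)}

Let $k=3$. The processes $\mathcal X$ and $\sum_i\delta_{\mathcal L_i}$ are continuous and have the same finite-dimensional laws, so we may identify them. For $\xi_0>0$, let $\varphi$ be the trapezoid with plateau $[\xi_0,c_*n\eps+1]$. Lemma~\ref{lem:flip} gives $\EE[Y^{\rm loop}_{x_0}(\varphi);\mathcal E_n]=0$. By \eqref{eq:det}, \eqref{eq:split} and Proposition~\ref{prop:asymp}(4),
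\[
\EE[Y^{\rm path}_{x_0}(\varphi);\mathcal E_n]=\sum_{b:\,x_b=x_0}\varphi(\xi_b)(DK^+)(b,b)+O(n^{-6})\le Ce^{-2\xi_0}+o(1).
\]
The same bound holds for a wider trapezoid $\varphi_1$. Taking expectations in \eqref{eq:compare} gives
\[
\limsup_{n\to\infty}\PP\big(\mu_{n,x_0}([\xi_0,c_*n\eps+1])\ge1\big)\le Ce^{-2\xi_0}.
\]

Let $\xi_0\to\infty$ and use \eqref{eq:vague}. The positions of the first $i$ strands met in the descent converge in probability to the distinct numbers $\mathcal L_1(0),\dots,\mathcal L_i(0)$. With probability tending to one, the descent therefore completes its crossings of each of these strands before it meets the next. If $H_n=0$ at the start, the $j$th strand separates the values $j-1$ and $j$. Since $H_n$ is constant along each side of a path, these strands belong to different paths. This also identifies the constant in \eqref{eq:height}.

Finally, take a tube around the graph of $\mathcal L_i$ over $[-T-1,T+1]$, thin enough to avoid the other curves. By (1), for large $n$ no path comes near its upper or lower side. The $i$th strand can thus leave the tube only through its ends. By \eqref{eq:cone} it enters on the left and exits on the right. The tube can be taken arbitrarily thin, so (4) follows. \qed

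\section{Proofs of Lemmas~\ref{lem:monomer} and~\ref{lem:stat}}\label{sec:lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:monomer}]
Multiply each entry $K(w',b')$ by $e^{B\cdot(b'-w')}$. This multiplies $G(b,w)$, $D(b,w)$ and $\mathsf Z_n(b,w)$ by $e^{-B\cdot(b-w)}$. In the new gauge $K$ is bounded and $G$ decays exponentially. We must show that $\mathsf Z_n(b,w)\le C_B$.

Take a shortest dual path from a face at $b$ to a face at $w$. Let $V$ equal $-2K$ on the edges that it crosses and zero elsewhere, so that $K+V$ is $K$ with these signs reversed. By the Kasteleyn condition, the alternating product of the entries of $K$ around a cycle of length $2j$ that encloses $l$ vertices has sign $(-1)^{j+l+1}$. For a cycle in the superposition of two coverings of $\GG_n\setminus\{b,w\}$, the number $l$ is odd exactly when the cycle encloses one of $b,w$ but not the other. This happens exactly when the cycle crosses the dual path an odd number of times. Hence all terms in the minor of $K_n+V$ without row $w$ and column $b$ have the same phase.

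Write this minor as a bordered determinant and divide by $\det K_n$. We obtain
\[
\mathsf Z_n(b,w)=|\det\mathsf A|,\qquad
\mathsf A=\begin{pmatrix}(I+K_n^{-1}V)_{\mathcal B}&K_n^{-1}(\cdot,w)\\ \one_b^{\mathsf T}&0\end{pmatrix}.
\]
Here $\mathcal B$ consists of $b$ and the black endpoints of the crossed edges, and the subscript denotes restriction to $\mathcal B\times\mathcal B$. The other black vertices contribute identity columns and have been dropped.

The dual graph is a square lattice, so we can extend the dual path to a doubly infinite monotone staircase. Its $i$th and $j$th edges are at distance at least $c|i-j|$. Let $S$ be multiplication by $1$ on one side of it and by $-1$ on the other. Then $SKS=K+V_\infty$, where $V_\infty$ is defined like $V$ for the whole staircase. Therefore
\[
Q:=S(I+GV_\infty)=SGSKS\qquad\text{satisfies}\qquad Q^2=I.
\]

Let $\|\cdot\|$ denote the sum of the absolute values of the entries of a matrix. The entries of $Q$ decay exponentially away from the diagonal. An entry with row in $\mathcal B$ and column outside $\mathcal B$ vanishes unless the column is next to one of the two added tails of the staircase. Thus $\|\one_{\mathcal B}Q\one_{\mathcal B^c}\|\le C_B$, whatever the distance from $b$ to $w$. The row and column sums of $|Q|$ are bounded, so
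\[
\|Q_{\mathcal B}^2-I\|=\|\one_{\mathcal B}Q\one_{\mathcal B^c}Q\one_{\mathcal B}\|\le C_B.
\]

Put $\mathsf A'=(S_{\mathcal B}\oplus1)\mathsf A$. The difference $\mathsf A'-(Q_{\mathcal B}\oplus1)$ has three sources. The border, with $G$ in place of $K_n^{-1}$, has norm at most $C_B$. So does the contribution of the boundedly many tail edges that touch $\mathcal B$. Finally, $D$ contributes $O(\log^2n)$ entries, each of size $O(\eps n^{1/8})=O(n^{-1/8})$ in the present gauge. Their sum is at most one for $n\ge n_0(B,T)$. Consequently $\|(\mathsf A')^2-I\|\le C_B$. Hadamard's inequality now gives $|\det\mathsf A|^2=|\det(\mathsf A')^2|\le e^{C_B}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stat}]
We regard $\varphi$ as multiplication by $\varphi(\xi_b)$, and treat two cases together.
\begin{itemize}
\item[(i)] $\mathcal B$ is column $x$, $P=\Pi_x$, and $\varrho=\eps$.
\item[(ii)] $\mathcal B$ is the union of two columns $x'<x$, $J=K^-\one_{x'}+K^+\one_x$, $P=\one_{\mathcal B}GJ$, and $\varrho=\eps\sqrt{x-x'}$.
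\end{itemize}
In case (ii) also put $N=\one_{\mathcal B}D_0J$. If $Kf=0$ between the two columns, then $K\one_{[x',x]}f=Jf$. This applies to the columns of the matrices $GJ$ and $D_0J$. Multiplying the identity by $G$ in both cases, and by $D_0$ in the first case, gives
\begin{equation}\label{eq:alg}
P^2=P,\qquad PN=N,\qquad NP=0.
\end{equation}
The sums converge absolutely, since in the vertical direction $G$ decays at rate $\lambda_0$ and $D_0$ grows at rate at most $\lambda_0/2$. In case (i), $P^2=P$ by Lemma~\ref{lem:proj}.

\emph{Commutator estimates.} Let $0\le\lambda\le\lambda_0/(2\eps)$. Use \eqref{eq:gauss} with the exponent $\eps\lambda+\lambda_0/(2\sqrt{|m|})$, and note that $\eps^2|m|\le C\varrho^2\le C$ for the entries that occur. It follows that all row and column sums of
\begin{equation}\label{eq:rows}
|P(b,b')|\,|\xi_b-\xi_{b'}|^je^{\lambda|\xi_b-\xi_{b'}|}
\quad\text{are at most}\quad C_j\varrho^je^{C\lambda^2}.
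\end{equation}
In particular $P$ is bounded on $\ell^2(\mathcal B)$. Write $\partial W=\varphi W-W\varphi$. A \emph{word of degree $j$} is a product $(\partial^{j_1}P)\cdots(\partial^{j_q}P)$ with $j_i\ge0$ and $\sum j_i=j$. For a word $W$ of degree $j\ge1$, and $\lambda,\lambda'$ in the range above,
\begin{equation}\label{eq:word}
\sum_{b,b'}e^{\lambda|\xi_b|}\,|W(b,b')|\,e^{\lambda'|\xi_{b'}|}\le C\eps^{-1}\varrho^je^{C(\lambda^2+\lambda'^2)}.
\end{equation}
To see this, expand the product over chains $b=b_0,\dots,b_q=b'$. In a nonzero term, some $b_i$ lies in the support of $\varphi$, which allows $O(1/\eps)$ choices. Then sum outwards from $b_i$ in both directions, using \eqref{eq:rows} and the Lipschitz bound on $\varphi$.

For small $z$, put $\chi_z=e^{z\varphi}-1$ and $P_z=e^{z\varphi}P(I+\chi_zP)^{-1}$. Since $(I+\chi_zP)P=e^{z\varphi}P$, we have $P_z^2=P_z$. Differentiation gives
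\[
\frac{dP_z}{dz}=\varphi P_z-P_z\varphi P_z=(\partial P_z)P_z,\qquad
\frac d{dz}\log\det(I+\chi_zP)=\tr(\varphi P_z).
\]
By induction, the coefficient $P^{(j)}$ of $z^j$ in $P_z$ is a fixed linear combination of words of degree $j$.

\emph{Proof of (1).} In case (i), the last display gives
\[
\frac{d^2}{dz^2}\log\det(I+\chi_zP)=-\tfrac12\tr\big((\partial P_z)^2\big).
\]
By \eqref{eq:det} and \eqref{eq:word}, the $j$th cumulant of $X^{M'}_x(\varphi)$ is $O(\eps^{j-1})=O(\eps^{j/2})$ for $j\ge2$. The mean is zero, so (1) follows.

\emph{Proof of (2).} Consider case (ii). Up to a constant, $Y=X_x(\varphi)-X_{x'}(\varphi)$ is the sum of $\varphi$ over the vertices of $\mathcal B$ that are matched along an edge of $J$. Its cumulants under $\nu$ are given by \eqref{eq:det} with the kernel $P$. Those under $\PP_n$ are given by the kernel $P+N$, up to errors that are exponentially small in $n$. Let $\Theta_z=(I+\chi_zP)^{-1}\chi_z$, which is a finitely supported matrix. As power series in $z$,
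\begin{equation}\label{eq:ratio}
\log\det(I+\chi_z(P+N))-\log\det(I+\chi_zP)=\sum_{q\ge1}\frac{(-1)^{q+1}}q\tr\big((\Theta_zN)^q\big).
\end{equation}
We have $\Theta_zP=I-(I+\chi_zP)^{-1}$ and $(I-P)(I+\chi_zP)^{-1}=I-P_z$. Hence $(I-P)\Theta_zP=P_z-P$. By \eqref{eq:alg}, $N=PN(I-P)$, so we may replace $\Theta_z$ by $P_z-P$ in \eqref{eq:ratio}. For each coefficient, this rearrangement is justified by \eqref{eq:rows} and Proposition~\ref{prop:asymp}(5).

Integrating \eqref{eq:word} against $e^{-c\lambda^3-c\lambda'^3}$ gives
\[
\sum_{b,b'}\varpi(\xi_b)|P^{(j)}(b,b')|\varpi(\xi_{b'})\le C_j\eps^{-1}\varrho^j,\qquad j\ge1.
\]
Since $|N(b,b')|\le C\eps\varpi(\xi_b)\varpi(\xi_{b'})$, we get $\tr(P^{(j_1)}N\cdots P^{(j_q)}N)=O(\varrho^{j_1+\dots+j_q})$ when all $j_i\ge1$. So the $j$th cumulants of $Y$ under $\PP_n$ and under $\nu$ differ by $O(\varrho^j)$. Under $\nu$ the $j$th cumulant is $O(\eps^{j/2})$, by (1). As $\eps\le\varrho\le C$, under $\PP_n$ it is $O(\varrho^{j/2})$. Therefore $\EE_nY^8\le C\varrho^4$, which is (2).

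\emph{Proof of (3).} Let $\varphi$ now equal $\varphi_i(\xi_b)$ on column $x_i$. Write the kernel $K_n^{-1}K^+$ on these columns as $\Pi+\mathsf R$, where $\Pi=\bigoplus_i\Pi_{x_i}$. By Proposition~\ref{prop:asymp}(2),(3), uniformly for bounded scaled coordinates,
\begin{equation}\label{eq:R}
\mathsf R(b,b')=\eps\,a_ba^*_{b'}\,\mathcal K(\tau_b,\xi_b;\tau_{b'},\xi_{b'})+o(\eps).
\end{equation}
By \eqref{eq:det}, each cumulant of $\sum_b\varphi(b)\eta_M(b)$ is a fixed linear combination of traces
\[
\tr\big(\varphi^{l_1}(\Pi+\mathsf R)\cdots\varphi^{l_q}(\Pi+\mathsf R)\big),\qquad l_i\ge1.
\]
Expand the product. The terms containing only $\Pi$ add up to the single-column cumulants under $\nu$. In order one they cancel the centring, and in higher orders they tend to zero by (1).

A term containing both kernels has, after a cyclic shift, a factor $\Pi\varphi^l\mathsf R$. The entries of this factor are $o(\eps)$ by \eqref{eq:R}, because $\Pi a=0$, $\Pi$ decays exponentially, and $\varphi^l\mathcal K$ is uniformly continuous on the relevant set. On the support of $\varphi$, which has $O(1/\eps)$ points, all other factors have bounded row and column sums. So these terms tend to zero.

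The term containing only $\mathsf R$ is a Riemann sum. By Lemma~\ref{lem:proj}, the periodic factor $a_ba^*_b$ has mean one per unit length. The limit is therefore $\tr(\varphi^{l_1}\mathcal K\cdots\varphi^{l_q}\mathcal K)$. Thus all cumulants converge to those of $\sum_i\mathcal X_{\tau_i}(\varphi_i)$. The Laplace transform of this variable is an entire Fredholm determinant, so its moments determine its law. This proves (3).
\end{proof}

\section{Proof of Proposition~\ref{prop:asymp}}\label{sec:steep}

In the first two lemmas, $U$ is a nontrivial real linear combination of $\log|Z_0|$, $\log|Z_1|$ and $\log|Z_2|$, plus a constant. The angles are real, so the multipliers of the $Z_i$ have modulus one and $U$ is single valued. It is harmonic apart from logarithmic singularities at angles. It is also $\sigma$-invariant, because $U-U\circ\sigma$ is harmonic on $\Sigma$ and vanishes on the real circles. For $e\in\R^2\setminus\{0\}$ write $U_e=e\cdot\Log$. The first lemma does not use the normalization \eqref{eq:normal}.

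\begin{lemma}\label{lem:zeros}
Each $U_e$ has exactly two critical points on $A$, and both are nondegenerate. The pair $(x_*,y_*)$ of Section~\ref{sec:scaling} exists, is unique and lies in $(0,1)^2$, and $k\le4$.
\end{lemma}

\begin{proof}
Suppose that $U$ has $N_0$ singular points, and that its infinite values change sign $N_1$ times around $A_0$. The $(1,0)$ part of $dU$ is a meromorphic form with $N_0$ simple poles, so it has $2g-2+N_0$ zeros. By symmetry, every extremum of $U$ along a real circle is such a zero. There are at least $N_0-N_1$ of them on $A_0$, and at least two distinct ones on each other circle. Hence $A$ carries at most $N_1$ zeros, counted with multiplicity.

For $U_e$, opposite arcs have opposite signs, so $N_1=2$. This proves the first claim. It also shows that the real linear system $F'(u_0)=F''(u_0)=0$ for $(x_*,y_*)$ is nonsingular. The signs of the infinite values of $\re F$ on $I_\alpha,I_\gamma,I_\beta,I_\delta$ are those of $-y_*$, $x_*$, $y_*-1$ and $1-x_*$. A multiple zero on $A$ forces $N_1=4$, which means $(x_*,y_*)\in(0,1)^2$. The multiplicity is then at most three.
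\end{proof}

\begin{lemma}\label{lem:descent}
Let $u\in\Sigma^+\cup A$ and $U(u)<h$. There is a curve through $\Sigma^+$, on which $U<h$, from $u$ to a point of $A_0$ that is not an angle and lies in one of the four arcs on whose angles $U=-\infty$.
\end{lemma}

\begin{proof}
Take the component of $\{U<h\}\cap\Sigma^+$ at $u$. Let $u'$ be a point of its closure where $U$ is smallest, allowing the value $-\infty$. The component contains a small disc or half-disc around $u'$. If $U(u')$ were finite, symmetry would make $u'$ a local minimum of $U$ on $\Sigma$, contrary to the minimum principle. So $u'$ is an angle with $U(u')=-\infty$, and we end the curve on $A_0$ close to it.
\end{proof}

Put $R_n(u)=\prod_{i=1}^nE(\beta_i,u)/E(\delta_i,u)$ and $t_n=\sum_{i=1}^n(\delta_i-\beta_i)-t\in\R^g$. As in \cite{BdT}, let
\[
\Omega_{b,w}(u,u')=\phi_b(u)\psi_w(u')\,\frac{R_n(u)}{R_n(u')}\,\frac{\theta(t_n+u'-u)}{\theta(t_n)E(u,u')}.
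\]
With this choice of $t_n$ the multipliers cancel, so $\Omega_{b,w}$ is a meromorphic $1$-form on $\Sigma$ in each variable. Its residue in $u$ at $u=u'$ is $-\phi_b(u')\psi_w(u')$. We verify the version of the formula of \cite{BdT} that we need.

\begin{lemma}\label{lem:formula}
Let $\mathsf U_1,\mathsf V_1,\mathsf U_2,\mathsf V_2$ be symmetric contours that cross $A$ in this cyclic order, in the direction of increasing $\zeta$. Suppose that the $\mathsf U_i$ cross $A_0$ in $I_\alpha\cup I_\beta$, that the $\mathsf V_j$ cross it in $I_\gamma\cup I_\delta$, and that no $\mathsf U_i$ meets a $\mathsf V_j$. Then
\begin{equation}\label{eq:D}
D(b,w)=\frac1{(2\pi\ii)^2}\int_{u'\in\mathsf V_1-\mathsf V_2}\int_{u\in\mathsf U_2-\mathsf U_1}\Omega_{b,w}(u,u').
\end{equation}
\end{lemma}

\begin{proof}
The cycle $\mathsf U_2-\mathsf U_1$ has the form $\Gamma-\sigma\Gamma$, with $\Gamma$ a closed curve in the closure of $\Sigma^+$. Such a curve is homologous to a combination of real circles, which $\sigma$ fixes. So $\mathsf U_2-\mathsf U_1$ is null-homologous. It therefore has a winding number $\iota$, which is locally constant on its complement and defined up to a constant. Following $A$ shows that $\iota(\mathsf V_1)-\iota(\mathsf V_2)=1$. Since $\iota$ is constant on each of $I_\gamma$ and $I_\delta$, one of the $\mathsf V_j$ passes through $I_\gamma$ and the other through $I_\delta$.

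Let $D'(b,w)$ be the right side of \eqref{eq:D}, for $w\in\GG_n$ and any $b\in\mathtt B$. Then $K(G+D')=I$. It remains to show that $G+D'$ vanishes at the black vertices just outside $\GG_n$, that is, when $x_b\in\{-1,2n+1\}$ and $0\le y_b\le2n$.

For these $b$, the divisor $-\mathbf d(b)+\sum_{i=1}^n(\beta_i-\delta_i)$ shows that $\phi_bR_n$ has poles in only one arc. This arc is $I_\delta$ if $x_b=-1$ and $I_\gamma$ if $x_b=2n+1$. The opposite arc is free for $(b,w)$. Normalize $\iota$ to vanish on the arc with the poles. By the residue theorem, the inner integral in \eqref{eq:D} equals $-2\pi\ii\,\iota(u')\phi_b(u')\psi_w(u')$. Only the contour $\mathsf V_j$ through the free arc contributes, and on it $\iota=1$ if $j=1$ and $\iota=-1$ if $j=2$. In both cases \eqref{eq:G} gives $D'(b,w)=-G(b,w)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:asymp}]
(1) No $U_e$ is constant on $A$, so $\mathcal O$ is nonempty. Near $u_0$ we have $U_{(1,v)}=\re(\kappa\zeta^2+O(\zeta^3))$. By Lemma~\ref{lem:zeros}, $u_0$ minimizes $U_e$ on $A$ exactly when $e$ is a positive multiple of $(1,v)$. Since $\Log(u_0)=0$, this proves the claims about $\mathcal O$.

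Let $e$ be a unit vector, and let $u_e$ minimize $U_e$ on $A$. It is a nondegenerate saddle point, so $U_e$ decreases as we leave $A$ perpendicularly. Lemma~\ref{lem:descent} gives a symmetric contour $\mathsf C_e$ through $u_e$ on which $U_e<U_e(u_e)$ at all other points. This contour crosses $A_0$ in an arc on whose angles $U_e=-\infty$. Such an arc is free for $(b,w)$ whenever the direction of $b-w$ is close to $e$. By periodicity, $|\phi_b\psi_w|\le Ce^{(b-w)\cdot\Log}$ on $\mathsf C_e$. For $B\in\mathcal O$ we have $U_e(u_e)<B\cdot e$. So the asserted bound holds for directions close to $e$, and then for all directions by compactness.

(2) Let $c_0>0$ be small. Outside the cone $|s|\le c_0m$, part (1) and compactness give $|G(b,w)|\le Ce^{-c|b-w|}$. This implies all the claims there, if $\lambda_0$ is small. Inside the cone, use the contour $\mathsf C_e$ with $e$ parallel to $(1,v)$. We may take it to be the segment $[-\ii r,\ii r]$ near $u_0$, with $r$ small. For small $c_0$ the rest of it contributes $O(e^{-cm})$. By \eqref{eq:hat},
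\[
G(b,w)=\frac1{2\pi\ii}\int_{-\ii r}^{\ii r}\hat\phi_b(\zeta)\hat\psi_w(\zeta)\,e^{m(\Lambda(\zeta)-v\zeta)-s\zeta}\,d\zeta+O(e^{-cm}).
\]
Since $|e^{-s\zeta}|=1$ on the segment, Laplace's method gives \eqref{eq:clt} uniformly in $s$. To get \eqref{eq:gauss}, move the segment to $\re\zeta=\lambda\operatorname{sgn}s$, with $\lambda\le\lambda_0\le r/4$. There $\re(\Lambda(\zeta)-v\zeta)\le2\kappa\lambda^2-\frac\kappa2(\operatorname{Im}\zeta)^2$, which gives the stated bound. The two horizontal connecting segments contribute $O(e^{-cm})$. Such errors are absorbed in \eqref{eq:gauss} if $\lambda_0$ is small, because $|s|\le c_0m$.

(3)--(5) Fix a new small $r\le\lambda_0/4$, and put $\zeta_j=re^{\ii\pi j/k}$ for $0\le j\le3$. By \eqref{eq:normal}, $\varsigma(-1)^j\re F(\zeta_j)>0$. Lemma~\ref{lem:descent}, applied to $\pm\re F$, gives a curve from $\zeta_j$ to $A_0$ on which $\varsigma(-1)^j\re F\ge c$. It does not depend on $n$. It ends in $I_\alpha\cup I_\beta$ if $(-1)^j=-\varsigma$, and in $I_\gamma\cup I_\delta$ otherwise.

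If $j\in\{0,k\}$, this curve starts on $A$. If $1\le j\le k-1$, we precede it by the segment $\eps(k-2j)+[0,r]e^{\ii\pi j/k}$ and a connecting segment of length $O(\eps)$. Reflection gives symmetric contours $\mathsf C_0,\dots,\mathsf C_3$, which cross $A$ at decreasing values of $\zeta$. We call the added segments of length $r$ and their reflections the \emph{local parts}. They are truncations of the contours $\eps\mathcal C_j$. For small $r$ we have on them
\begin{equation}\label{eq:localF}
\varsigma(-1)^j\,n\re F(\eps z)\ge c|z|^k-C.
\end{equation}

Contours of opposite parity are at distance at least $c\eps$ from each other. For two local parts this holds by construction, and otherwise the values of $\re F$ separate them. So Lemma~\ref{lem:formula} applies, with $u$ on the contours $\mathsf C_i$ such that $(-1)^i=-\varsigma$. A pair $u\in\mathsf C_i$, $u'\in\mathsf C_j$ with $|i-j|=1$ carries the sign $j-i$ in \eqref{eq:D}.

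Let $D_0$ be the part of \eqref{eq:D} in which both variables lie on local parts. Then $KD_0=0$ and $D_0K=0$. Put $o_n=2n(x_*,y_*)$. The function $\theta$ is periodic and positive on $\R^g$, so the theta factor in $\Omega_{b,w}$ is controlled uniformly in $n$. The contours stay away from the angles, and periodicity gives on them
\[
|\Omega_{b,w}(u,u')|\le C\eps^{-1}\exp\big(n\re F(u)-n\re F(u')+C|b-o_n|+C|w-o_n|\big).
\]
Points of $\mathcal W_T$ are within $c_*n+o(n)$ of $o_n$. Hence $D-D_0=O(e^{-cn})$ on $\mathcal W_T$ if $c_*$ is small.

On the local parts, substitute $\zeta=\eps z$ and $\zeta'=\eps z'$. By \eqref{eq:hat} and the definition of $F$,
\[
\Omega_{b,w}=-\eps\,\hat\phi_b(\eps z)\hat\psi_w(\eps z')\,e^{\Phi_b(z)-\Phi_w(z')}\,\frac{1+O(\eps|z-z'|)}{z-z'}\,dz\,dz',
\]
where
\[
\Phi_p(z)=nF(\eps z)+\frac{\tau_p}{\kappa\eps^2}\big(\Lambda(\eps z)-v\eps z\big)-\xi_pz.
\]
For $|\tau_p|\le T$ the middle term is $O(|z|^2)$. By \eqref{eq:localF}, the integrand is therefore bounded by
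\begin{equation}\label{eq:dom}
C\eps\exp\big(-c|z|^k-c|z'|^k-\xi_b\re z+\xi_w\re z'\big).
\end{equation}
Also $\Phi_p(z)-(\varsigma z^k/k+\tau_pz^2-\xi_pz)\to0$ locally uniformly in $z$. Dominated convergence and \eqref{eq:Ktilde} now give (3).

If $k=3$, then $\re z\ge1$ and $\re z'\le-1$ on the local parts. For $\xi_b,\xi_w\ge-T$, the integral of \eqref{eq:dom} is thus at most $C\eps e^{-\xi_b-\xi_w}$, which proves (4). Finally, $|z|,|z'|\le2r/\eps\le\lambda_0/(2\eps)$ on the local parts. Bounding $|\re z|$ by $|z|$ and $|\re z'|$ by $|z'|$ in \eqref{eq:dom} proves (5).
\end{proof}

\end{document}
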